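\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{klem}{Key Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\sEnd}{\mathcal{E}nd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
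\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}
\title{Noncommutative Deformations of Symplectic Singularities and
Moduli of Constellations.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Y$ be a conical symplectic singularity which has a projective
symplectic resolution. We construct a single noncommutative crepant
resolution $\Lambda$ of $Y$ such that, for every projective symplectic
resolution $X$ of $Y$,
\begin{itemize}
\item[(1)] $X$ is a connected component of a fine moduli space of stable
$\Lambda$-modules,
\item[(2)] the tautological bundle gives a derived equivalence between $X$
and $\Lambda$.
\end{itemize}
If $Y=V/\Gamma$ with $\Gamma\subset Sp(V)$ finite, then $\Lambda$ can be
taken Morita equivalent to $\C[V]*\Gamma$. This proves the symplectic
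analogue of the Craw--Ishii conjecture in all dimensions. The stability
conditions come from projective modules over a quantization of $Y$.
\end{abstract}

\section{Introduction}

Gordon and Stafford [GS] used a family of filtered bimodules to relate the
spherical Cherednik algebra of a symmetric group to a Hilbert scheme, and
Musson [M] did the same for a cyclic subgroup of $SL_2\C$. The two
constructions share three features. The bimodules are projective. Their
associated graded modules are spaces of sections of line bundles on a crepant
resolution of $V/\Gamma$. Finally, by [H1] and [IN], this resolution is the
main component of the $\Gamma$-Hilbert scheme. The first two features have
since been extended to all Kleinian singularities [Bo] and to all conical
symplectic resolutions [BPW]. The third says that the resolution is a moduli
space of modules over the skew group ring $\C[V]*\Gamma$. In this paper we
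deduce a general form of the third feature from the first two.

A {\it $\Gamma$-constellation} is a $\C[V]*\Gamma$-module which is
isomorphic to $\C\Gamma$ as a $\Gamma$-module. The Craw--Ishii conjecture
[CI] asserts that for $\Gamma\subset SL_3\C$ every projective crepant
resolution of $\C^3/\Gamma$ is a moduli space of stable constellations. It
was proved in [CI] for abelian groups and by Yamagishi [Y] in general. The
case of surfaces goes back to Kronheimer [Kr]. In higher dimensions one asks
for a component of the moduli space. The basic symplectic example is Haiman's
theorem [H1], and the problem is raised for the wreath products $G\wr S_m$,
with $G\subset SL_2\C$, in [H2, Section 7.2]. The resolutions of these
quotients are quiver varieties [BC], but that description does not involve
the group $G\wr S_m$. Bezrukavnikov and Kaledin [BK1] constructed a family of
constellations on any symplectic resolution of $V/\Gamma$, and Kaledin [Ka]
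constructed tilting bundles on all conical symplectic resolutions. What has
been missing is a reason for the fibres of such bundles to be stable.

Here is the setting. Let $Y$ be a normal affine variety of dimension $2n$
with an action of $\T=\mathbb{G}_m$, such that $\OO(Y)$ is non-negatively
graded and $\OO(Y)_0=\C$. Suppose that the smooth locus of $Y$ has a
symplectic form $\omega$ of weight $\ell>0$. By a {\it resolution} we mean a
projective resolution $X\to Y$ to which $\omega$ extends as a symplectic
form, and we assume that there is one. The resolutions are then exactly the
projective crepant resolutions of $Y$.

Let $\Lambda$ be an $\OO(Y)$-algebra which is finitely generated as a module,
with orthogonal idempotents $e_1,\ldots,e_r$ of sum $1$. A finite dimensional
module $N$ has dimension vector $[N]=(\dim e_iN)_i$. Fix
$\dd\in\mathbb{N}^r$ and a linear map $\theta:\Z^r\to\Q$ with
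$\theta(\dd)=0$. A module of dimension vector $\dd$ is {\it $\theta$-stable}
if $\theta([N])>0$ for all its proper nonzero submodules $N$. We call
$\theta$ {\it generic} if $\theta(\dd')\neq0$ whenever $0<\dd'<\dd$. In that
case the stable modules have a fine moduli space $M_\theta(\Lambda,\dd)$,
which is projective over $Y$; see [Ki] and [V, Section 6.2]. A vector bundle
$\cV$ on $X$ is {\it tilting} if it has no higher self-extensions and
$R\Gamma(\cV\otimes-)$ is an equivalence from $D^b(\mathrm{Coh}\,X)$ to
$D^b(\End(\cV)\text{-mod})$.

\medskip
\noindent{\bf Main Theorem.} {\it There are an algebra $\Lambda$ and a
dimension vector $\dd$, depending only on $Y$, with the following properties.

\noindent (1) Every resolution $X$ is isomorphic over $Y$ to a connected
component of $M_\theta(\Lambda,\dd)$ for some generic $\theta$.

\noindent (2) The tautological bundle on this component is tilting, and its
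endomorphism algebra is $\Lambda$.

\noindent (3) If $Y=V/\Gamma$ for a finite subgroup $\Gamma$ of $Sp(V)$, we
can take $\Lambda$ Morita equivalent to $\C[V]*\Gamma$, in such a way that
$M_\theta(\Lambda,\dd)$ is the moduli space of $\theta$-stable
$\Gamma$-constellations.}
\medskip

By (2), $\Lambda$ is a noncommutative crepant resolution in the sense of [V].
So all the commutative resolutions of $Y$ are obtained from one
noncommutative resolution by varying the stability condition. The theorem
applies for instance to cotangent bundles of flag varieties, Slodowy
varieties, and conical resolutions which are quiver varieties or Coulomb
branches. We do not prove that $M_\theta(\Lambda,\dd)$ has no further
components.

The argument runs as follows. Section 2 collects the geometry that we need.
In Section 3 we show that, for a suitable quantization $U$ of $\OO(Y)$, rigid
vector bundles on every resolution give projective $U$-modules. In Sections 4
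and 5 we follow the method of [BK1] and [Ka]. Modulo a large prime, $U$ is
the ring of sections of an Azumaya algebra on each resolution, and its
completion at the vertex of $Y$ acquires a grading. This produces $\Lambda$.
The main new step is the Key Lemma in Section 6. A homogeneous map of vector
bundles which is invertible at a $\T$-fixed point remains invertible there
after quantization. This gives linear inequalities for the submodules of the
module attached to that point, and there are enough of them to force
stability.

\section{Symplectic Resolutions}

Let $X$ be a resolution, with tangent sheaf $\Theta$. The action of $\T$
lifts to $X$, and $X\to Y$ is an isomorphism over the smooth locus. We have
$H^i(X,\OO_X)=0$ for $i>0$ and $H^1(X,\C)=0$, and
$\Pic(X)\otimes\C=H^2(X,\C)$. Any two resolutions are isomorphic in
codimension one, so the space $\mathfrak{c}=H^2(X,\C)$ does not depend on
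$X$. For these facts see [BPW, Section 2]. By [N] there are finitely many
resolutions, and the nef cone of each is spanned by finitely many globally
generated line bundles. By [Ka, Theorems 1.4 and 1.8] each resolution has a
$\T$-equivariant tilting bundle.

\begin{lem}\label{weights}
(1) The spaces $H^0(X,\sEnd\,\Omega^1)$ and $H^1(X,\Theta)$ vanish in weights
less than $-\ell$.\\
(2) The algebra $\OO(Y)$ has no nonzero derivation of weight at most $-\ell$.
\end{lem}
\pf The form $\omega$ identifies $\Theta$ with $\Omega^1$, raising weights by
$\ell$. At the limit under $t\to0$ of a general point of $X$, the cotangent
space has non-negative weights. Taylor expansion at this point shows that
$H^0(X,\Omega^1\otimes\Omega^1)$ has non-negative weights. This proves the
first assertion.

Let $X_0$ be the fibre over the vertex. The quotient $\overline{X}$ of
$(X\times\mathbb{A}^1)\setminus(X_0\times0)$ by $\T$ is a projective
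orbifold, obtained from $X$ by adding a smooth divisor $D$. The group $\T$
fixes $D$, and acts with weight $j$ on $\Omega^1(\log D)(jD)|_D$. Therefore
$H^q(X,\Omega^1)$ and $H^q(\overline{X},\Omega^1(\log D))$ agree in weights
$\leq0$. By Hodge theory for orbifolds [St, Section 1], the second space is a
subquotient of $H^{q+1}(X,\C)$, on which $\T$ acts trivially. So
$H^1(X,\Omega^1)$ has non-negative weights and $H^0(X,\Omega^1)$ has positive
weights. This proves (1). It also proves (2), because $1$-forms on the smooth
locus of $Y$ extend to $X$ by [GKKP].
\epf

We use two standard principles repeatedly; compare [BK1, Section 2]. Let $S$
be a non-negatively graded ring, finitely generated over $S_0$, where $S_0$
is a field or a complete discrete valuation ring. Let $\mm$ be its graded
maximal ideal, and let $Z$ be a projective $S$-scheme with a compatible
action of $\T$ and an equivariant ample bundle. We call the fibre of $Z$ over
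$\mm$ the {\it core}.
\begin{itemize}
\item[(G1)] Every nonempty closed $\T$-stable subset of $Z$ contains a fixed
point of the core. In particular, a bounded above equivariant complex with
coherent cohomology is zero if its derived restriction to the core is zero.
\item[(G2)] If $I\subseteq\mm$ is a homogeneous ideal, then equivariant
coherent sheaves on $Z$ are equivalent to compatible systems of equivariant
coherent sheaves on the schemes $Z\otimes_SS/I^j$.
\end{itemize}
The second is the graded form of Grothendieck's existence theorem.

The spaces $M_\theta(\Lambda,\dd)$ also exist, and are projective over $Y$,
when the ground ring is a complete discrete valuation ring. The construction
is the same, using [Se]. They represent a functor, so they commute with base
change.

\section{Morita Theory for Quantizations}

A {\it quantization} of $X$ over a field $k$ is a $\T$-equivariant sheaf
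$\cA$ of flat complete $k[[h]]$-algebras, where $h$ has weight $\ell$,
together with an isomorphism $\cA/h\cA\cong\OO_X$ under which
$h^{-1}[\;,\;]$ induces the Poisson bracket. For sheaves of $\cA$-modules,
sections and cohomology will mean the direct sums of the weight spaces. Thus
$\Gamma(\cA)$ is a flat graded deformation of $\OO(Y)$ over $k[h]$.

Call an equivariant vector bundle $F$ {\it rigid} if $\Ext^i(F,F)=0$ for
$i>0$. Line bundles and summands of tilting bundles are rigid. A rigid bundle
deforms uniquely to an equivariant locally free left $\cA$-module $\cF$, and
all endomorphisms of $F$ lift to $\cF$. The same holds for right modules.

Over $\C$ there is a quantization $\cA_\lambda$ for each
$\lambda\in\mathfrak{c}$, and the following hold; see [L1, Section 2] and
[BPW, Sections 3 and 5.1].
\begin{itemize}
\item[(Q1)] The sheaf $\cA_0$ has an equivariant anti-automorphism $\tau$
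which is the identity modulo $h$ and sends $h$ to $-h$.
\item[(Q2)] The endomorphism sheaf of the right $\cA_\lambda$-module
deforming a line bundle $L$ is isomorphic to $\cA_{\lambda+c_1(L)}$. Modulo
any power of $h$, the sheaves $\cA_\lambda$ and these isomorphisms depend
polynomially on $\lambda$.
\item[(Q3)] The graded deformation $\Gamma(\cA_\lambda)$ of $\OO(Y)$ does not
depend on $X$.
\end{itemize}
Set $U_\lambda=\Gamma(\cA_\lambda)/(h-1)$. Let $\mathcal{C}_\lambda$ be the
category of equivariant coherent $\cA_\lambda$-modules, modulo those killed
by a power of $h$. The functors $\overline{H}^i(M)=H^i(X,M)/(h-1)$ form a
$\delta$-functor from $\mathcal{C}_\lambda$ to finitely generated
$U_\lambda$-modules. We say that $\lambda$ is {\it good} if $U_\lambda$ is a
simple ring and, for every resolution $X$, no nonzero object of
$\mathcal{C}_\lambda$ is killed by all the $\overline{H}^i$.

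\begin{lem}\label{good}
Good parameters exist. If $Y=V/\Gamma$ and $\mathcal{W}$ is the Weyl algebra
of $V$, there is a good $\lambda$ such that $\Gamma(\cA_\lambda)$ is the Rees
algebra of $\mathcal{W}^\Gamma$, with $h$ in degree $2$.
\end{lem}
\pf Outside a countable union of hyperplanes, $U_\lambda$ is simple and
abelian localization holds for every $X$; see [L2] and [L4, Section 1.3].
Such a $\lambda$ is good. By [L3, Section 3] the quantization
$\mathcal{W}^\Gamma$ of $\OO(V/\Gamma)$ arises from some $\lambda$. It is
Morita equivalent to the simple ring $\mathcal{W}*\Gamma$, so it is simple
and has finite global dimension. For resolutions of quotient singularities,
finite global dimension implies derived localization; see [GL] and
[L4, Section 1.4].
\epf

The next result plays the role of the Morita equivalences in [GS] and
[M, Section 5].

\begin{thm}\label{proj}
Let $\lambda$ be good, and let $\cF$ be the $\cA_\lambda$-module deforming a
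rigid bundle $F$. Then there are a free equivariant $\cA_\lambda$-module
$\mathcal{P}$ of finite rank and homogeneous maps
$\iota:\cF\to\mathcal{P}$ and $\rho:\mathcal{P}\to\cF$ such that $\rho\iota$
is a power of $h$.
\end{thm}
\pf Let $i>0$. The $\OO(Y)$-module $H^i(X,F)$ is finitely generated and
torsion, and it contains $H^i(X,\cF)/h$. Hence $\overline{H}^i(\cF)$ is a
torsion module over the noetherian domain $U_\lambda$. It is also finitely
generated over the ring $\End(\cF)$, whose action commutes with that of
$U_\lambda$, since $\End(\cF)/h=\End(F)$ contains $\OO(Y)$. A nonzero element
of $U_\lambda$ which kills a finite set of generators for this second action
kills the whole module. As $U_\lambda$ is simple, $\overline{H}^i(\cF)=0$.
The same argument applies to the dual right module $\cF^\vee$.

By Serre vanishing, every object of $\mathcal{C}_\lambda$ is a quotient of a
sum of deformed line bundles. Descending induction on $i$ now shows that
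$\overline{H}^i=0$ on $\mathcal{C}_\lambda$ for $i>0$. Given an object $M$,
choose a map from a free module to $M$ which is surjective on
$\overline{H}^0$. Its cokernel is killed by every $\overline{H}^i$, so it is
zero. Thus every object is a quotient of a free module.

The functors $M\mapsto\overline{H}^i(\mathcal{H}om(\cF,M))$ also form a
$\delta$-functor, and for $i>0$ they vanish on free modules by the first
paragraph. By descending induction they vanish identically for $i>0$. So an
epimorphism from a free module to $\cF$ splits in $\mathcal{C}_\lambda$.
\epf

\section{Reduction Modulo $p$}

Fix a good parameter $\lambda$. If $Y=V/\Gamma$, take the one in Lemma
\ref{good}. On each resolution $X$ choose an equivariant tilting bundle
$F=\bigoplus_aF_a$, with the $F_a$ indecomposable as equivariant bundles.
Then the fibre of $\End(F_a)$ at the vertex of $Y$ is a local algebra. Choose
also an equivariant ample line bundle $L$ such that
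\begin{equation}\label{ample}
F^\vee\otimes L\ \text{ is globally generated and }\
H^1(X,F^\vee\otimes L)=0.
\end{equation}
Fix maps $\iota,\rho$ as in Theorem \ref{proj} for $L$ and for each $F_a$,
and fix a basis of $\mathfrak{c}$ consisting of classes of line bundles.

The cohomology groups of an equivariant bundle on $X$ are finitely generated
graded $\OO(Y)$-modules, so their weights are bounded below. We can therefore
choose an integer $K\geq2$ such that, for every $X$,
\begin{itemize}
\item[(a)] the groups $H^i(X,\wedge^j\Theta)$ vanish in weights
$\leq-K\ell$;
\item[(b)] $K$ exceeds the exponent of $h$ in each $\rho\iota$, and the first
cohomology groups of $F$, $L$ and their duals vanish in weights
$\leq w-K\ell$, for each weight $w$ of a component of one of the maps
$\iota,\rho$;
\item[(c)] $\OO(Y)$ has a presentation in degrees less than $K\ell$.
\end{itemize}

There is a finitely generated ring $R\subset\C$ which contains the
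coordinates of $\lambda$, and over which the varieties, forms and bundles
above are defined. We may assume that the sheaves and maps in (Q1)--(Q3),
Lemma \ref{good} and Theorem \ref{proj} are defined over $R$ modulo $h^K$.
In (Q2) we only use the line bundles in our basis. After enlarging $R$,
generic flatness shows that the following persist in every geometric fibre
over $\Spec R$: the variety $Y$ is normal; the $X$ are distinct resolutions,
with $H^i(X,\OO_X)=0$ for $i>0$; the chosen generators of each nef cone are
globally generated and have ample product; $F$ is tilting and the algebras
attached to the $F_a$ are local; and Lemma \ref{weights}, (\ref{ample}) and
(a)--(c) hold.

By [C] the ring $R$ embeds in $\Z_p$ for infinitely many primes $p$. Fix such
an embedding with $p$ large, and in particular prime to $2\ell$. Put
$\F=\overline{\F}_p$. {\it From now on $X$ and $Y$ denote the varieties over
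$\F$}, and other base rings are shown by subscripts. Note that the
coordinates of $\lambda$ reduce to elements of $\F_p$.

\begin{lem}\label{extend}
For each parameter $\mu$ with coordinates in $\F_p$, the reduction of
$\cA_\mu/h^K$ extends to a quantization $\cA_\mu$ of $X$. The isomorphisms in
(Q1) and (Q2) extend to these quantizations. So do those in (Q3) and Lemma
\ref{good} for the parameter $\lambda$, and the conclusion of Theorem
\ref{proj} holds for $L$ and the $F_a$.
\end{lem}
\pf Let $j\geq K$. The obstructions to extending an equivariant deformation
of the sheaf of algebras $\OO_X$, or an isomorphism between two of them, from
$\F[h]/h^j$ to $\F[h]/h^{j+1}$ lie in the weight $-j\ell$ parts of the groups
in (a). So they vanish. Rigid bundles deform without obstruction, and by (b)
the maps $\iota,\rho$ extend. Their composite is then a power of $h$ times an
automorphism, which can be absorbed into $\rho$. By (c), a flat graded
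deformation of $\OO(Y)$ has a presentation in degrees less than $K\ell$, so
it is determined by its reduction modulo $h^K$.
\epf

Let $\Fr:X\to X^{(1)}$ be the Frobenius morphism. We regard $\OO_{X^{(1)}}$
as the sheaf $\OO^p$ of $p$th powers, so that weights on $X^{(1)}$ are $p$
times the corresponding weights on $X$. Quantizations with the property in
the next lemma are called Frobenius-constant in [BK2]. We need to know that
our particular quantizations have it.

\begin{lem}\label{centre}
The centre $\cZ$ of $\cA_\lambda$ is equivariantly isomorphic to
$\OO^p[[h]]$, by a map which reduces modulo $h$ to the inclusion
$\OO^p\subset\OO_X$.
\end{lem}
\pf A sheaf of algebras has the same centre as the endomorphism sheaf of a
locally free module of rank one. Since $\lambda$ has coordinates in $\F_p$,
repeated use of (Q2) reduces us to the case of $\cA=\cA_0$.

Work on a $\T$-stable affine open set, and put
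$\cZ_j=\{a\in\cA\mid[a,\cA]\subseteq h^{j+1}\cA\}$. The image of $\cZ_1$ in
$\OO_X$ is the Poisson centre $\OO^p$. Suppose that $\cZ_j$ maps onto $\OO^p$
for some $j\geq1$. For $a\in\cZ_j$ the derivation $h^{-j-1}[a,-]$ induces a
Poisson vector field, which corresponds under $\omega$ to a closed $1$-form
$\beta(a)$. Since $\cZ_1,\ldots,\cZ_j$ have the same image in $\OO_X$,
\[
\cZ_j\cap h\cA=h\cZ_{j-1}=h\cZ_j+h^j\cA .
\]
The map $\beta$ kills $h\cZ_j$ and sends $h^j\cA$ onto the exact forms. By
the Cartier isomorphism it therefore induces a derivation
$\delta:\OO^p\to\Omega^1_{X^{(1)}}$. These derivations glue to a global
endomorphism $\delta$ of $\Omega^1_{X^{(1)}}$ of weight $-j\ell$.

If $p$ does not divide $j$, this weight does not occur on $X^{(1)}$. If
$j\geq2p$, then $\delta=0$ by Lemma \ref{weights}. Finally $a$ and $\tau(a)$
have the same image in $\OO^p$, and $\beta(\tau(a))=(-1)^j\beta(a)$. So
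$\delta=0$ for $j=p$ as well. Thus any element of $\cZ_j$ can be corrected by
an element of $h^j\cA$ so as to lie in $\cZ_{j+1}$. In the limit we obtain
$\cZ/h\cZ=\OO^p$.

Hence $\cZ$ is a flat commutative equivariant deformation of $X^{(1)}$. The
obstruction to extending a trivialization from $\F[h]/h^j$ to
$\F[h]/h^{j+1}$ lies in the weight $-j\ell$ part of $H^1(X^{(1)},\Theta)$.
Two extensions differ by a vector field of the same weight. So there is a
unique trivialization modulo $h^p$. The map $\tau$ preserves it and
identifies the next obstruction with its negative, so that obstruction is
zero. The later ones vanish by Lemma \ref{weights}.
\epf

By (G2) we can now regard $\cA=\cA_\lambda$ as an equivariant sheaf of
algebras on $X^{(1)}\times\mathbb{A}^1$, where $\mathbb{A}^1=\Spec\F[h]$. It
is locally free of rank $p^{2n}$ and restricts to $\Fr_*\OO_X$ at $h=0$. In
the same way the deformations $\cF_a$ and $\cL$ of $F_a$ and $L$ become
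$\cA$-modules which are vector bundles on $X^{(1)}\times\mathbb{A}^1$. Write
$\cD$, $\overline{\cF}_a$ and $\overline{\cL}$ for the restrictions of $\cA$,
$\cF_a$ and $\cL$ to $h=1$, and set $U=\Gamma(\cD)$.

\begin{thm}\label{azu}
(1) The sheaf $\cD$ is an Azumaya algebra on $X^{(1)}$, with no higher
cohomology.\\
(2) The modules $\overline{\cF}_a$ and $\overline{\cL}$ are direct summands
of free $\cD$-modules of finite rank.\\
(3) The functor $R\Gamma$ is an equivalence between the derived categories of
quasi-coherent $\cD$-modules and of $U$-modules.\\
(4) The $\OO(Y^{(1)})$-algebra $U$ does not depend on $X$.
\end{thm}
\pf (1) The vanishing follows from that of $H^i(X,\OO_X)$ by the graded
Nakayama lemma. The orbit map of a point $(x,1)$ extends to a morphism
$\gamma:\mathbb{A}^1\to X^{(1)}\times\mathbb{A}^1$, and $h$ vanishes at
$\gamma(0)$. An ideal of the fibre $\cD_x$ extends to a saturated graded
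ideal of $\gamma^*\cA$. This ideal is stable under the derivations
$h^{-1}[a,-]$, since they are inner away from $0$. So its fibre at $0$ is a
Poisson ideal in the fibre of $\Fr_*\OO_X$, which is
$\F[z_1,\ldots,z_{2n}]/(z_1^p,\ldots,z_{2n}^p)$. The bracket is symplectic,
so such an ideal is stable under all partial derivatives and is trivial.
Therefore $\cD_x$ is simple, and it is a matrix algebra.

(2) This is contained in Lemma \ref{extend}.

(3) Put $\cF=\bigoplus_a\cF_a$, and let $N$ be an equivariant line bundle on
$X^{(1)}$. The natural map
\[
\cF\otimes^L_{\End(\cF)}R\Hom(\cF,\cA\otimes N)\longrightarrow\cA\otimes N
\]
is an isomorphism at $h=0$, because $F$ is tilting. By (G1) it is an
isomorphism. The modules $\cD\otimes N$ generate the derived category, so by
(2) the module $\cD$ is a generator. It has no higher self-extensions by (1).

(4) The graded algebra $\Gamma(\cA)$ is independent of $X$ by Lemma
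\ref{extend}. Each resolution gives a graded isomorphism from
$\OO(Y^{(1)})[h]$ to its centre, since $\OO(Y^{(1)})$ is the Poisson centre
of $\OO(Y)$. Any two such isomorphisms agree modulo $h$. If they first differ
at order $h^j$, we get a nonzero derivation of $\OO(Y^{(1)})$ of weight
$-j\ell$. Then $p$ divides $j$, which contradicts Lemma \ref{weights}(2).
\epf

\section{Graded Models}

As $X$ and $Y$ are defined over $\F_p$, we now identify them with $X^{(1)}$
and $Y^{(1)}$. A hat will denote base change to the completed local ring of
$Y$ at its vertex. Thus $\widehat{X}$ is a regular scheme whose closed points
are those of the core, and Theorem \ref{azu} gives
\begin{equation}\label{equiv}
D^b(\mathrm{Coh}(\widehat{X},\widehat{\cD}))\simeq
D^b(\widehat{U}\text{-mod}).
\end{equation}
Setting $h=1$ destroyed the action of $\T$. We show that an action reappears
after completion. We allow ourselves to compose the action on $X$ with a map
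$t\mapsto t^m$, $m>0$, which does not change the orbits. For vector bundles
the next lemma is due to Vologodsky [BF, Appendix].

\begin{lem}\label{graded}
There is an equivariant Azumaya algebra $\cB$ on $X$ such that
$\widehat{\cB}\cong\widehat{\cD}$.
\end{lem}
\pf Let $X_j$ be the $j$th infinitesimal neighbourhood of the core. It is
projective. So the pairs consisting of $t\in\T$ and an algebra isomorphism
$t^*\cD|_{X_j}\to\cD|_{X_j}$ form an affine group scheme $G_j$ of finite
type. We have $H^1(X,\cD/\OO_X)=0$, so $\cD$ has no nontrivial infinitesimal
deformations as an Azumaya algebra. Hence the image of $G_j\to\T$ contains
every infinitesimal neighbourhood of $1$, and it equals $\T$.

Replace $G_j$ by the image of $G_i\to G_j$ for $i\gg j$. The maps
$G_{j+1}\to G_j$ are now faithfully flat. Their kernels are subgroups of
vector groups, so they are unipotent. Choose a cocharacter of $G_0$ whose
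image in $\T$ has positive degree. An extension of $\mathbb{G}_m$ by a
unipotent group over $\F$ splits, so this cocharacter lifts compatibly to all
the $G_j$. Now (G2) gives $\cB$, and $\cB$ is Azumaya by (G1).
\epf

Let $\oo$ be the ring of integers in a large enough finite extension of the
fraction field of the Witt vectors $W(\F)$. We identify an algebraic closure
of this field with $\C$, by an isomorphism over $R$. The idea of splitting an
Azumaya algebra by lifting it to characteristic zero is taken from [Ka].

\begin{lem}\label{split}
The algebra $\cB$ lifts to an equivariant algebra $\cB_\oo$ on $X_\oo$ which
is the endomorphism sheaf of a vector bundle. In particular
$\widehat{\cD}=\sEnd(E)$ for a vector bundle $E$ on $\widehat{X}$.
\end{lem}
\pf The higher cohomology of $\cB$ is graded and has zero completion, so it
vanishes. Hence $H^2(X,\cB/\OO_X)=0$. By obstruction theory and (G2), $\cB$
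lifts to an equivariant Azumaya algebra over $W(\F)$. The Brauer class of its
restriction to $X_\C$ is killed by $p^n$. Since $p$ is large,
$H^2(X_\C,\Z/p)$ is spanned by Chern classes of line bundles, and the Kummer
sequence shows that the Brauer group of $X_\C$ has no $p$-torsion. So for
$\oo$ large enough the class vanishes on the generic fibre of $X_\oo$. As
$X_\oo$ is regular, it vanishes on $X_\oo$.
\epf

By a {\it model} we mean a graded $\OO(Y_\oo)$-algebra $\Lambda$, finitely
generated as a module and flat over $\oo$, with orthogonal idempotents
$e_1,\ldots,e_r$ of degree zero and sum $1$, such that
\begin{itemize}
\item[(i)] over the smooth locus of $Y_\oo$, the algebra $\Lambda$ is the
endomorphism sheaf of a vector bundle;
\item[(ii)] the $\widehat{\OO}_Y$-algebra $\widehat{\Lambda}_\F$ is the basic
algebra $e\widehat{U}e$ of $\widehat{U}$, and the $e_i$ are primitive in it.
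\end{itemize}
We write $\dd$ for the dimension vector of the fibres of the bundle in (i).

\begin{thm}\label{model}
A model exists. If $Y=V/\Gamma$, there is a model which is Morita equivalent
to $\oo[V]*\Gamma$, with $\dd$ corresponding to the regular representation.
\end{thm}
\pf Choose one resolution and put $B=\Gamma(\cB_\oo)$. As $\cB$ has no higher
cohomology, $B$ is flat over $\oo$ and $\widehat{B}_\F=\widehat{U}$. The
finite dimensional graded algebra $B/\mm B$ has a complete set of primitive
orthogonal idempotents of degree zero. They lift to the finite $\oo$-algebra
$B_0$. Take one of them for each simple module, let $e$ be their sum, and set
$\Lambda=eBe$.

Now let $Y=V/\Gamma$, so that $U=\mathcal{W}_\F^\Gamma$. The $p$th powers of
the linear generators make $\mathcal{W}_\F$ an Azumaya algebra over
$V^{(1)}$. By the proof of Theorem \ref{azu}(4), this gives the same
$\OO(Y^{(1)})$-algebra structure on $U$ as before. The averaging idempotent
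generates the unit ideal of $\mathcal{W}*\Gamma$ over $\C$, and hence over
$\F$ for large $p$. So $U$ is Morita equivalent to $\mathcal{W}_\F*\Gamma$.

The fibre of $\mathcal{W}_\F$ at the origin is $\End(\Sigma)$, where $\Sigma$
is a projective representation of $\Gamma$ of dimension $p^n$. Since $p$ does
not divide $|\Gamma|$, we can make $\Sigma$ a linear representation. For the
same reason the splitting extends $\Gamma$-equivariantly to the completion,
which is therefore $\End(\Sigma)\otimes\F[[V^{(1)}]]$. Thus $\widehat{U}$ is
Morita equivalent to $\F[[V^{(1)}]]*\Gamma$, as in [BK1]. Take
$\Lambda=e(\oo[V]*\Gamma)e$, where $e$ is a sum of primitive idempotents of
$\oo\Gamma$, one for each irreducible representation.
\epf

\section{Proof of the Main Theorem}

Fix a model $\Lambda$, and let $X$ be any resolution. Let $E$ be the bundle
on $\widehat{X}$ given by Lemma \ref{split}. For a closed point $x$ the fibre
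$E_x$ is a $\widehat{U}$-module of dimension $p^n$. Using (ii) we identify
$\widehat{U}$-modules with $\widehat{\Lambda}_\F$-modules. The dimension
vector of a module of finite length then records its composition factors. The
ranks of the bundles $e_iE$ can be computed over the smooth locus of $Y$, so
$[E_x]=\dd$. Everything now rests on the following result.

\begin{thm}\label{stable}
There is a generic $\theta$ such that $E_x$ is $\theta$-stable for every
closed point $x$ of $\widehat{X}$.
\end{thm}

\noindent{\bf Proof of the Main Theorem.} We show that $\Lambda_\C$ has
properties (1) and (2). Part (3) then follows from Theorem \ref{model}. Let
$\theta$ be as in Theorem \ref{stable}, and let $M=M_\theta(\Lambda,\dd)$.
This is a projective $Y_\oo$-scheme with an action of $\T$. By (i) it is
isomorphic to $Y_\oo$ over the smooth locus. Let $\cX$ be the closure of this
open set in $M$.

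{\it Step 1. The special fibre.} Stability is an open condition, so the
family $eE$ defines a proper morphism $f:\widehat{X}\to\widehat{M}_\F$. By
(\ref{equiv}), for closed points $x\neq y$ we have $\Hom(E_x,E_y)=0$, and the
Kodaira--Spencer map $T_xX\to\Ext^1(E_x,E_x)$ is bijective. So $f$ is
injective on closed points and bijective on their tangent spaces. Hence $f$
is a closed immersion. It is also open, because a surjection from a
noetherian local ring onto a regular local ring of the same embedding
dimension is an isomorphism.

{\it Step 2. The scheme $\cX$ is a connected component of $M$, and is smooth
over $\oo$.} Let $x$ be a closed point of $\widehat{X}$. Then $f(x)\in\cX$,
since $\widehat{X}$ is irreducible. The local ring of $\cX$ at $f(x)$ has
dimension $2n+1$. By Step 1 the local ring of $M$ there has embedding
dimension at most $2n+1$. So near $f(x)$ the schemes $\cX$ and $M$ coincide
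and are smooth over $\oo$. The core of $\cX$ is connected, because $Y_\oo$ is
normal. It contains the core of $X$ as an open and closed subset, so the two
are equal. The claim follows from (G1), and we have
$\widehat{\cX}_\F=\widehat{X}$.

{\it Step 3. The tautological bundle $\cV$ on $\cX$ is tilting.} The sheaf
$\cE=\sEnd(\cV)$ is equivariant and restricts to $e\widehat{\cD}e$ on
$\widehat{X}$. Let $N$ be an equivariant line bundle on $\cX$. By Theorem
\ref{azu} the natural maps
\[
\Lambda\longrightarrow R\Gamma(\cE),\qquad
\cE\otimes^L_\Lambda R\Gamma(\cE\otimes N)\longrightarrow\cE\otimes N
\]
become isomorphisms after reduction to $\F$ and completion. By (G1) they are
isomorphisms. Hence $\cV_\C$ is tilting, with endomorphism algebra
$\Lambda_\C$.

{\it Step 4. We have $\cX_\C\cong X_\C$.} Regard $\omega^n$ as a rational
section of the relative canonical bundle of $\cX$. It has no poles on the
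generic fibre, since $Y_\C$ has canonical singularities, and it is a unit at
the generic point of the special fibre. So it is regular. It has no zeros on
$\widehat{X}$, and hence none on $\cX$ by (G1). Thus $\cX_\C$ is a crepant
resolution, and equals $X'_\C$ for one of our finitely many resolutions $X'$.

The birational map between $\cX$ and $X'_\oo$ is an isomorphism on the
generic fibres and at the generic points of the special fibres. So it is an
isomorphism in codimension one. An ample bundle on $\cX$ therefore
corresponds to a line bundle $N$ on $X'_\oo$ which is ample on $X'_\C$. Some
power of $N$ is a product of positive powers of all the chosen generators of
the nef cone, so $N$ is ample on $X'_\oo$. Taking Proj of the rings of
sections gives $\cX\cong X'_\oo$. By Step 2, the birational map between $X$
and $X'$ is then an isomorphism over the vertex, and by (G1) it is an
isomorphism. Distinct resolutions remain distinct over $\F$, so $X'=X$.
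\epf

It remains to prove Theorem \ref{stable}. Let $P_a$ and $Q$ be the
completions of $\Gamma(\overline{\cF}_a)$ and $\Gamma(\overline{\cL})$. By
Theorem \ref{azu}(2) they are projective $\widehat{U}$-modules, and
\begin{equation}\label{hom}
\Hom(P_a,E_x)=\Hom_\cD(\overline{\cF}_a,E_x),\qquad
\Hom(Q,E_x)=\Hom_\cD(\overline{\cL},E_x).
\end{equation}
If $r_a$ is the rank of $F_a$, these spaces have dimensions $r_ap^n$ and
$p^n$. So the formula
\[
\theta_a([N])=\dim\Hom(P_a,N)-r_a\dim\Hom(Q,N)
\]
defines a linear map $\theta_a:\Z^r\to\Z$ with $\theta_a(\dd)=0$.

\begin{klem}
If $x$ is a closed point of $\widehat{X}$ and $N$ is a submodule of $E_x$,
then $\theta_a([N])\geq0$ for all $a$.
\end{klem}
\pf Fix a dimension vector $\dd'$, and consider the set of points $x$ of the
core such that $E_x$ has a submodule of dimension vector $\dd'$. This set is
closed, since Grassmannians are proper. By Lemma \ref{graded}, applied to
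$X$, the group $\T$ acts on the algebra $\widehat{U}/\mm\widehat{U}$, and
$E_{tx}$ is the twist of $E_x$ by $t$. Being connected, $\T$ fixes the
classes of the simple modules. So our set is $\T$-stable, and if it is
nonempty it contains a fixed point. We may therefore assume that $x$ is fixed
by $\T$.

By (\ref{ample}) there are $r_a$ homogeneous sections of $F_a^\vee\otimes L$
whose values at $x$ form a basis of the fibre. After shifting the gradings on
the copies of $L$, they define an equivariant map
$\phi:F_a\to L^{\oplus r_a}$ which is invertible at $x$. By the vanishing in
(\ref{ample}), $\phi$ lifts to an equivariant map of $\cA$-modules
\[
\widetilde{\phi}:\cF_a\longrightarrow\cL^{\oplus r_a}.
\]
This is a map between vector bundles of the same rank on
$X^{(1)}\times\mathbb{A}^1$, and it restricts to $\Fr_*\phi$ at $h=0$. Its
degeneracy locus is closed and $\T$-stable, and does not contain $(x,0)$.
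Since $x$ is fixed, $(x,0)$ lies in the closure of the orbit of $(x,1)$. So
$\widetilde{\phi}$ is invertible at $(x,1)$.

Setting $h=1$ and taking sections gives a map $P_a\to Q^{\oplus r_a}$, and
hence a commutative diagram
\[
\begin{array}{ccc}
\Hom(Q,N)^{\oplus r_a}&\longrightarrow&\Hom(P_a,N)\\
\downarrow&&\downarrow\\
\Hom(Q,E_x)^{\oplus r_a}&\longrightarrow&\Hom(P_a,E_x).
\end{array}
\]
The vertical maps are injective, and the bottom map is bijective by
(\ref{hom}). So the top map is injective, as required.
\epf

To make one of these inequalities strict we need some $K$-theory. Let
$K_0(\widehat{U})$ be the Grothendieck group of finitely generated projective
$\widehat{U}$-modules. It is dual to the lattice $\Z^r$ of dimension vectors.

\begin{lem}\label{span}
(1) The vector $\dd$ is primitive.\\
(2) The classes of the modules $P_a$ span $K_0(\widehat{U})\otimes\Q$.
\end{lem}
\pf The functor $R\Gamma(E\otimes-)$ identifies $K_0(\widehat{X})$ with
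$K_0(\widehat{U})$. The image of $[\OO]$ has pairing
$\chi(\OO,\OO_x)=1$ with $[E_x]$. This proves (1).

Write the restriction of $\overline{\cF}_a$ to $\widehat{X}$ as
$E\otimes J_a$, so that $[J_a]$ corresponds to $[P_a]$. The vector bundles
$\overline{\cF}_a$ and $\Fr_*F_a$ are the restrictions of $\cF_a$ to $h=1$
and $h=0$. By homotopy invariance,
\begin{equation}\label{classes}
[E]\,[J_a]=\Fr_*[F_a]\quad\text{in }K_0(\widehat{X}).
\end{equation}
The $F_a$ are the indecomposable summands of a tilting bundle on
$\widehat{X}$, so their classes span $K_0(\widehat{X})$. Classes of rank zero
are nilpotent, so any class of nonzero rank is a unit in
$K_0(\widehat{X})\otimes\Q$. In particular $\Fr_*$ is surjective on this
group, because $\Fr_*\Fr^*$ is multiplication by $[\Fr_*\OO]$. As $[E]$ is
also a unit, (2) follows from (\ref{classes}).
\epf

\noindent{\bf Proof of Theorem \ref{stable}.} Let $N$ be a submodule of $E_x$
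such that $\theta_a([N])=0$ for all $a$, and put $c=p^{-n}\dim\Hom(Q,N)$.
Then
\[
\dim\Hom(P_a,N)=c\dim\Hom(P_a,E_x)\quad\text{for all }a.
\]
By Lemma \ref{span}, $[N]=c\,\dd$ and $c$ is an integer. So $N=0$ or $N=E_x$.
With the Key Lemma, this shows that every $E_x$ is stable for
$\sum_a\theta_a$. Only finitely many dimension vectors lie between $0$ and
$\dd$, so the same holds for every nearby $\theta$ with $\theta(\dd)=0$.
Since $\dd$ is primitive, we can choose such a $\theta$ to be generic.
\epf

\section{Concluding remarks}

We first return to the groups which motivate [M]. Let $G\subset SL_2\C$ be
finite and let $\Gamma=G\wr S_m$ act on $\C^{2m}$. The following special case
of the Main Theorem answers the question from [H2] mentioned in the
introduction.

\begin{cor}
Every projective crepant resolution of $\C^{2m}/\Gamma$ is a connected
component of a fine moduli space of stable $\Gamma$-constellations, and the
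universal constellation gives a derived McKay equivalence. In particular this
holds for the resolution $Y_{\Gamma,m}$ of [W] and [M, Section 1].
\end{cor}

The module $Q$ in Section 6 is the analogue of the shift bimodules of [GS]
and [M]. Before completion it is a projective module of rank one whose
associated graded module is $H^0(X,L)$. For Kleinian singularities the
Grothendieck group of $X$ is rationally spanned by line bundles, so modules
of this kind would suffice in Lemma \ref{span}. In general it is not, which
is why we also quantize bundles of higher rank.

The last step of the Key Lemma is the usual argument that a nonvanishing
determinantal semi-invariant implies semistability; see [Ki] and [SV].
Quantization is what supplies the semi-invariants. Step 1 of the proof of the
Main Theorem is close to arguments in [BKR] and [BP]. For a criterion which
assumes that the tilting bundle is globally generated, see [Kar]. No such
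assumption is needed here.

We do not determine the chamber which contains $\theta$. In particular we do
not decide when the main component of the $\Gamma$-Hilbert scheme itself is
crepant, and our results do not give a new proof of [H1].

\end{document}
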